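# Mass deformations and topological mirror symmetry for all semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the topological mirror symmetry conjecture of Bu, Davison, Ibáñez Núñez, Kinjo and Pădurariu for Higgs bundles. The result holds for every pair of Langlands dual semisimple groups, in every genus and degree. It is an isomorphism of complexes of Hodge modules on the whole Hitchin base. The main tool is a smooth mass deformation, which forces every support into the anisotropic locus.

## 1. Introduction

### 1.1. The theorem

Let $C$ be a smooth connected complex projective curve of genus $g$, with canonical bundle $K$. Let $G$ be a connected semisimple group of rank $r$, with maximal torus $T$, cocharacter lattice $X$, Weyl group $W$ and centre $Z$. Write $\check G,\check T,\check Z$ for the dual objects. A positive definite rational $W$-invariant form identifies $\mathfrak t$ with $\check{\mathfrak t}$ and extends to invariant forms $\langle\ ,\ \rangle$ on $\mathfrak g$ and $\check{\mathfrak g}$. For each line bundle $L$, the two groups then have the same Hitchin base $\mathcal A^L$.

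Let $\mathcal H^L$ be the stack of semistable pairs $(E,\phi)$, where $E$ is a $G$-bundle and $\phi\in H^0(\operatorname{ad}E\otimes L)$. Its *torsion loop stack* $\mathcal I^L$ classifies triples $(E,\phi,s)$, where $s$ is an automorphism of $(E,\phi)$ of finite order [K3]. We have the good moduli morphism and the Hitchin map
$$\mathcal I^L\xrightarrow{\ p\ }I^L\xrightarrow{\ h\ }\mathcal A^L .$$
The conjugacy class of $s$ is locally constant. Where it is the class of $s_0\in G$, the pair $(E,s)$ is a bundle for the possibly disconnected group $H=Z_G(s_0)$. Its adjoint bundle is $\mathfrak h_E=(\operatorname{ad}E)^s$.

Sheaves are monodromic mixed Hodge modules, as in [BDIKP], with coefficients in a sufficiently large cyclotomic field $\Lambda\subset\mathbb C$. Functors are derived. We suppress Tate twists, which are fixed by normalizing pure complexes to weight zero.

Define a sheaf $\mathcal{BPS}^L$ on $I^L$ in two cases.

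* **$L=K$.** Let $\hat{\mathcal I}=T^*[-1]\mathcal I^K$, with good moduli morphism $\hat p$ and Donaldson–Thomas sheaf $\varphi_{\hat{\mathcal I}}$ for the standard orientation. Put $\mathcal{BPS}^K={}^p\mathcal H^0(\hat p_*\varphi_{\hat{\mathcal I}})$. This sheaf is supported on the zero section $I^K$ [BDIKP, Theorem 7.2.15].
* **$\deg L>2g-2$.** The stack $\mathcal I^L$ is smooth. Put $\mathcal{BPS}^L={}^p\mathcal H^0p_*(IC_{\mathcal I^L}\otimes\mathrm{or}^{\otimes\deg L})$. Here $\mathrm{or}$ is the orientation local system of the orthogonal bundle $\mathfrak h_E|_x$. Its isomorphism class is independent of $x\in C$.

For even $\deg L$, the second sheaf computes stringy intersection cohomology, by Lemma 4 below.

Set $\mathcal K^L_G=h_*\mathcal{BPS}^L$. The group $Z$ acts on it through $s\mapsto zs$. An element $\zeta\in\check Z=\operatorname{Hom}(\pi_1(G),\mathbb C^*)$ acts by the locally constant function $\zeta(\deg E)$. For $d\in\pi_1(G)$ and $e\in\pi_1(\check G)=\operatorname{Hom}(Z,\mathbb C^*)$, let $\mathcal K^L_G(d,e)$ be the summand of degree $d$ on which $Z$ acts by $e$.

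**Theorem 1.** *Suppose that $L=K$ or $\deg L>2g-2$. For all $d,e$ there is an isomorphism on $\mathcal A^L$*
$$\mathcal K^L_G(d,e)\cong\mathcal K^L_{\check G}(e,d).$$
*In particular, the two cohomologies are isomorphic as graded Hodge structures with perverse filtration. Both sides depend only on the cyclic subgroups generated by $d$ and by $e$.*

For $L=K$, the statement on cohomology is Kinjo's form of [BDIKP, Conjecture 10.3.18]. The original conjecture uses the full loop stack. The main theorem of [K3] naturally identifies its BPS sheaf with the direct image of $\mathcal{BPS}^K$.

### 1.2. Previous results

Hausel and Thaddeus [HT] conjectured topological mirror symmetry for $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ in coprime degree. Groechenig, Wyss and Ziegler [GWZ1] proved it, and Maulik and Shen [MS1] proved a sheaf-theoretic version. In non-coprime degree, intersection cohomology was treated by Mauri [M] in rank two, and by Maulik and Shen [MS2] for $\mathrm{SL}_n$ with $\deg L>2g-2$. Kinjo and Koseki [KK] related twisted Higgs bundles to BPS sheaves for $\mathrm{GL}_n$.

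For general $G$, the known comparisons concern open subsets of the base. Donagi and Pantev [DP] proved duality of generic fibres. Ngô [N] proved geometric stabilization on the anisotropic locus. On that locus, [GWZ2] described the inertia stack and compared stringy point counts for dual groups. Chaudouard–Laumon [CL] and Halleck-Dubé [HD] extended stabilization to truncated fibrations over the generically regular semisimple locus.

De Cataldo, Fringuelli, Fernandez Herrero and Mauri [dCFFM] proved that the logarithmic Hitchin direct image decomposes into Ngô strings. They also announced an explicit determination of those strings. That announcement overlaps the sector $s=1$ of Theorem 2 below.

Theorem 1 treats all semisimple groups, all twisted sectors, the whole base, and the canonical bundle. To my knowledge, the conjecture was open outside type A in genus at least two.

### 1.3. Method

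Kydonakis and Zhao [KZ, Theorem B and Appendix B] retain a parabolic reduction of the residue of a logarithmic Higgs field. This makes the map to the residue eigenvalues, or *masses*, smooth. They then adjoin the masses to the Hitchin base.

In §3 we construct a version of their family that is proper over the Hitchin base, and pass to its inertia stack. Smoothness prevents a support from lying over a hyperplane in the space of masses. For generic masses, the residue theorem forces anisotropy. This last use of generic eigenvalues is familiar from [CBVdB, HLRV].

In §4 we compute the complex on the anisotropic locus, with an answer symmetric in $G$ and $\check G$. In §5 we remove the poles by vanishing cycles, following the strategy of [MS1, KK, KM].

## 2. A symmetric formula

Call $L$ *large* if its degree is even and at least $4g+2$. Then $L\cong K(D)$ for a nonempty reduced divisor $D$. Fix this isomorphism, a point $\infty\in D$ and a square root of $L$.

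Suppose that $a\in\mathcal A^L$ is regular semisimple at $\infty$. Let $\pi:Y_a\to C$ be its normalized cameral cover. This $W$-cover carries a tautological invariant section $\lambda_a$ of $\mathfrak t\otimes\pi^*L$. Put
$$\mathbb V_a=(H_1(Y_a,\Lambda)\otimes X)^W,\qquad \gamma(a)=\tfrac12\dim\mathbb V_a .$$

Write $\tilde a$ for $a$ together with a point of $Y_a$ above $\infty$. Let $W_{\tilde a}$ be the stabilizer of the component of $Y_a$ containing that point. Let $R_{\tilde a}\subset W_{\tilde a}$ be generated by the stabilizers of points of this component.

The *anisotropic locus* $\mathcal A^\circ$ is the open set of such $a$ with $\mathfrak t^{W_{\tilde a}}=0$. The choices of $\tilde a$ form a $W$-torsor $\tilde{\mathcal A}\to\mathcal A^\circ$. Higgs bundles over $\mathcal A^\circ$ have no invariant proper parabolic reduction, so they are stable.

For $(s,\kappa)\in T\times\check T$, let $W(s,\kappa)$ be generated by the reflections in the roots $\alpha$ with $\alpha(s)=1$ and $\check\alpha(\kappa)=1$. Define
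$$\tilde{\mathcal B}=\{(\tilde a,s,\kappa): W_{\tilde a}\text{ fixes }s\text{ and }\kappa,\quad R_{\tilde a}\subset W(s,\kappa)\},\qquad \mathcal B=\tilde{\mathcal B}/W. \tag{1}$$
By anisotropy, only finitely many pairs $(s,\kappa)$ occur, all of finite order. Each defines a closed subset of $\tilde{\mathcal A}$ (see §4.2), which we give its reduced structure. Thus $\mathcal B$ is finite over $\mathcal A^\circ$. The group $Z\times\check Z$ acts on it by multiplying $s$ and $\kappa$.

Let $S$ run over the images in $\mathcal A^\circ$ of the irreducible components of $\mathcal B$. The components with image $S$ form a finite covering of a dense open subset of $S$. Let $\mathbb W_S$ be its permutation local system. On a smaller open subset, the $\mathbb V_a$ form a variation of Hodge structure $\mathbb V_S$ of rank $2\gamma_S$.

**Theorem 2.** *For large $L$ there is a $Z\times\check Z$-equivariant isomorphism on $\mathcal A^L$*
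$$\mathcal K_G^L\cong\bigoplus_S\ \bigoplus_{j=0}^{2\gamma_S}IC_{\overline S}\Big(\mathbb W_S\otimes\textstyle\bigwedge^j\mathbb V_S\Big)[\,j-\gamma_S\,].$$

Definition (1) is unchanged when $G$ and $\check G$ are exchanged. So Theorem 2 gives the isomorphism of Theorem 1 for large $L$. The last assertion of Theorem 1 follows from the automorphisms $(s,\kappa)\mapsto(s^m,\kappa^{m'})$ of $\mathcal B$, with $m,m'$ prime to all orders that occur.

### Two preliminary lemmas

We use the standard fact that $(E,\phi)$ is semistable if and only if its adjoint Higgs bundle is semistable. For semistable $(E,\phi)$ and a line bundle $N$, it implies
$$\deg N<0\ \Longrightarrow\ \{\psi\in H^0(\operatorname{ad}E\otimes N):[\phi,\psi]=0\}=0. \tag{2}$$

**Lemma 3.** *Let $\deg L>2g-2$. Then $\mathcal I^L$ is smooth. For any effective divisor $\Delta$, restriction to $\Delta$ is a smooth map from each component of $\mathcal I^{L(\Delta)}$ to the stack of $L(\Delta)$-twisted $H$-Higgs bundles on $\Delta$.*

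*Proof.* The relative obstruction space is $\mathbb H^2(\mathfrak h_E(-\Delta)\to\mathfrak h_E\otimes L)$. Its dual consists of the sections of $\mathfrak h_E\otimes KL^{-1}$ commuting with $\phi$, so it vanishes by (2). The case $\Delta=0$ is the first assertion. ∎

Call a component of $I^L$ *relevant* if $\mathcal I^L$ has finite stabilizers over a dense open subset of it.

**Lemma 4.** *If $\deg L>2g-2$ is even, then $\mathcal{BPS}^L$ is the sum of the intersection complexes of the relevant components.*

*Proof.* This is the part of perverse degree zero in the cohomological integrality theorem for smooth stacks [BDIKP, §1.2]. That theorem applies to smooth quotient stacks with affine diagonal and a good moduli space, provided the tangent representations at closed points are orthogonal.

Let $\Gamma$ be the reductive stabilizer of a closed point. Apply Riemann–Roch to the $\Gamma$-isotypic parts of $\mathfrak h_E\to\mathfrak h_E\otimes L$. It identifies the tangent representation with $\operatorname{Lie}\Gamma\oplus(\mathfrak h_E|_x)^{\oplus\deg L}$, which is orthogonal. ∎

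## 3. The mass deformation

In §§3–4, $L=K(D)$ is large.

**Proposition 5.** *There are finitely many relevant components, and each is proper over $\mathcal A^L$. The support of every simple summand of $\mathcal K_G^L$ meets $\mathcal A^\circ$.*

*Proof.* **Step 1: a proper family.** The good moduli space $M$ of $\mathcal H^L$ is quasi-projective and proper over $\mathcal A^L$ [dCFFM]. Let $\mathcal X\to\mathcal H^L$ be the projective morphism that chooses, at each $x\in D$, a Borel subalgebra $\mathfrak b_x\subset\operatorname{ad}E|_x$ containing $\operatorname{Res}_x\phi$.

Choose regular dominant characters $\theta_x$ such that
$$\sum_{x\in D}\theta_x(w_x\check\varpi)\ne0 \tag{3}$$
for every fundamental coweight $\check\varpi$ and every $(w_x)\in W^D$. This excludes finitely many hyperplanes. The $\theta_x$ define a relatively ample line bundle on $\mathcal X$.

Let $\mathcal X^\theta$ be its GIT semistable locus relative to $M$. The good moduli space of $\mathcal X^\theta$ is projective over $M$. Every point above a stable Higgs bundle belongs to $\mathcal X^\theta$.

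We claim that $\mathcal X^\theta$ has finite stabilizers. Otherwise some closed point has a nontrivial one-parameter group of automorphisms. This reduces $(E,\phi)$ to a proper Levi subgroup. The connected centre of that Levi acts on $(E,\phi)$ and preserves every $\mathfrak b_x$. It contains a multiple of a conjugate of a fundamental coweight. By (3), that cocharacter has nonzero weight on the linearization, contradicting semistability.

Thus $\mathcal X^\theta$ is a Deligne–Mumford stack, proper over $\mathcal A^L$.

**Step 2: smoothness over the masses.** Let $\mathfrak n_x$ be the nilradical of $\mathfrak b_x$. Projecting the residues to $\mathfrak b_x/\mathfrak n_x=\mathfrak t$ gives
$$q=(m_x)_{x\in D}:\mathcal X^\theta\longrightarrow\mathfrak t^D .$$
Let $\mathfrak b_E,\mathfrak n_E\subset\operatorname{ad}E$ be the subsheaves of sections with values in $\mathfrak b_x$, respectively $\mathfrak n_x$, along $D$. Deformations relative to $q$ are governed by
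$$\mathfrak b_E\xrightarrow{[\,\cdot\,,\phi]}\mathfrak n_E\otimes K(D).$$
Since $\mathfrak b_E^\vee\cong\mathfrak n_E(D)$, this complex is Serre self-dual. Its $\mathbb H^0$ vanishes by Step 1, so its $\mathbb H^2$ vanishes. Hence $q$ is smooth.

The inertia stack $\mathcal J$ of $\mathcal X^\theta$ is also smooth over $\mathfrak t^D$. Indeed, its local charts are fixed loci of finite-order automorphisms of smooth $\mathfrak t^D$-schemes. Let $J$ be its coarse space. We obtain a proper map
$$\tilde h=(h,q):J\longrightarrow\mathcal A^L\times_{(\mathfrak t/W)^D}\mathfrak t^D ,$$
and $\tilde h_*\Lambda$ is semisimple by the decomposition theorem.

Let $\ell$ be a nonzero linear form on $\mathfrak t^D$. The function $\ell\circ q$ is smooth on $\mathcal J$, so proper base change gives $\varphi_\ell(\tilde h_*\Lambda)=0$. The vanishing cycle functor $\varphi_\ell$ is the identity on complexes supported in $\{\ell=0\}$. Therefore **no support of $\tilde h_*\Lambda$ lies in $\{\ell=0\}$**.

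**Step 3: generic masses are anisotropic.** By Step 2, a general point $(a,(m_x))$ of any support satisfies
$$\alpha(m_\infty)\neq0,\qquad\sum_{x\in D}\varpi(w_xm_x)\neq0 \tag{4}$$
for all roots $\alpha$, all fundamental weights $\varpi$ and all $(w_x)\in W^D$. In particular, $a$ is regular semisimple at $\infty$.

Suppose that $\mathfrak t^{W_{\tilde a}}\ne0$. Then $W_{\tilde a}$ lies in a proper parabolic subgroup of $W$. After changing $\tilde a$, it fixes a fundamental weight $\varpi$. On the chosen component of $Y_a$, the section $\varpi(\lambda_a)$ descends to a section of $K(D)$. Its residues have the form $\varpi(w_xm_x)$. They sum to zero, contradicting (4). Hence $a\in\mathcal A^\circ$.

The target of $\tilde h$ is finite over $\mathcal A^L$. It follows that every support of the direct image of $\Lambda_J$ on $\mathcal A^L$ meets $\mathcal A^\circ$.

**Step 4: $J$ covers every relevant component.** Let $(E,\phi,s)$ be a general point of a relevant component. Lemma 3 applies to evaluation at $\infty$, and $\operatorname{Lie}H$ contains a Cartan subalgebra of $\mathfrak g$. So $\phi(\infty)$ is regular semisimple in $\mathfrak g$.

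We claim that $(E,\phi)$ is stable. Otherwise it has an invariant proper parabolic reduction of degree zero. At the generic point of $C$, this parabolic contains the centralizer torus of $\phi$, and hence contains $s$. Thus $s$ preserves the reduction. The associated Levi bundle is then a specialization of $(E,\phi,s)$ with infinite stabilizer. It lies over the same point of $I^L$, contradicting relevance.

At each $x\in D$, choose a Borel subgroup of the connected centralizer of $s(x)$ whose Lie algebra contains the residue. It contains $s(x)$. Enlarge it to a Borel subgroup of $\operatorname{Aut}(E|_x)$. Since $(E,\phi)$ is stable, these choices lift $(E,\phi,s)$ to $\mathcal J$.

The proper map $J\to I^L$ therefore covers every relevant component. This proves finiteness and properness. By the decomposition theorem, the intersection complex of each such component is a shifted summand of the direct image of $\Lambda_J$. Lemma 4 and Step 3 finish the proof. ∎

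## 4. The anisotropic locus

The components of the inertia stack are described by quasi-split groups, as in [GWZ2]. We need Kostant sections for these groups that are compatible with the action of $Z$.

### 4.1. Sectors and compatible pinnings

Let $\mathfrak a\subset X_{\mathbb R}$ be the closed fundamental alcove. Let $\Omega$ be its stabilizer in the extended affine Weyl group of the adjoint group. This group is abelian. Write
$$\omega(y)=w_\omega y+\omega(0),\qquad z_\omega=\exp(2\pi i\,\omega(0)).$$
The homomorphism $\omega\mapsto z_\omega$ maps $\Omega$ onto $Z$. Call its kernel $\Omega_G$.

Let $\Pi$ consist of the simple roots and the lowest root of each simple factor. These roots index the walls of $\mathfrak a$, and each $w_\omega$ permutes them. Choose nonzero root vectors $u_\alpha$ for $\alpha\in\Pi$.

**Lemma 6.** *There is a finite abelian subgroup $\tilde\Omega\subset N_{G_{\rm sc}}(T_{\rm sc})$ that permutes the $u_\alpha$ and maps onto $\{w_\omega\}\cong\Omega$, with central kernel.*

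*Proof.* We may assume that $G$ is simple, with lowest root $\alpha_0$. Let $u=\sum_{\alpha\in\Pi}u_\alpha$ be Kostant's cyclic element [Ko].

Multiplying a lift of $w_\omega$ by a torus element, we can arrange that it sends $u$ to
$$\sum_{\alpha\text{ simple}}u_\alpha+c\,u_{\alpha_0}.$$
This element and $u$ are conjugate and lie in the same Kostant slice. Hence $c=1$.

Let $\tilde\Omega$ consist of all lifts of the $w_\omega$ that fix $u$. It permutes the $u_\alpha$, and its intersection with $T_{\rm sc}$ is the centre. It is abelian because it centralizes the regular element $u$. ∎

For rational $y\in\mathfrak a$, put $s_y=\exp(2\pi iy)$ and $H_y=Z_G(s_y)^\circ$. Let $W_y$ be the Weyl group of $H_y$, and let $\Gamma_y$ be the stabilizer of $y$ in $\Omega_G$. We use the following standard facts about alcoves.

* Conjugacy classes of finite order in $G$ correspond to $\mathfrak a_{\mathbb Q}/\Omega_G$.
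* The roots in $\Pi$ whose walls contain $y$ form a base for $H_y$. The corresponding $u_\alpha$ therefore pin $H_y$.
* We have $\operatorname{Stab}_W(s_y)=W_y\rtimes\Gamma_y$ and $\pi_0Z_G(s_y)=\Gamma_y$.
* We have $s_{\omega y}=z_\omega\,w_\omega(s_y)$.

For each homomorphism $\tau:H_1(C,\mathbb Z)\to\Omega_G$, fix a lift $\tilde\tau$ to $\tilde\Omega$. It exists because $H_1(C,\mathbb Z)$ is free abelian and $\tilde\Omega$ is abelian.

A *sector* is a pair $\sigma=(y,\tau)$ with $\operatorname{im}\tau\subset\Gamma_y$. The lift $\tilde\tau$ defines a flat $Z_G(s_y)$-bundle $P_\sigma$. It twists $H_y$ into a pinned quasi-split group scheme $H_\sigma$ on $C$. Let $\mathcal M_\sigma\to\mathcal A_\sigma$ be the Hitchin fibration of $H_\sigma$, restricted to the preimage of $\mathcal A^\circ$.

Twisting $P_\sigma$ identifies $H_\sigma$-torsors with $Z_G(s_y)$-bundles whose $\Gamma_y$-torsor is identified with $\tau$. These identifications form a torsor under $\Gamma_y$.

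A lift of $\omega\in\Omega$ to $\tilde\Omega$ commutes with $\tilde\tau$. Conjugation by it thus gives a pinned isomorphism $H_{(y,\tau)}\to H_{(\omega y,\tau)}$, independent of the lift. On triples, its effect is
$$(E,\phi,s)\longmapsto(E,\phi,z_\omega s).$$
For $\omega\in\Gamma_y$, it changes the identification with $\tau$ by $\omega$.

Writing $M_\sigma$ for the coarse spaces, we conclude that
$$I^L|_{\mathcal A^\circ}=\Big(\coprod_\sigma M_\sigma\Big)\Big/\Omega_G , \tag{5}$$
and that the residual action of $\Omega/\Omega_G$ is the action of $Z$.

The pinnings and $L^{1/2}$ define Kostant sections of all the $\mathcal M_\sigma$. They have two properties.

**(a)** The group $\Omega$ permutes them, because it preserves the pinnings.

**(b)** Their underlying $G$-bundles have degree zero. Indeed, such a bundle is the twist of $P_\sigma$ by $L^{1/2}$ through the sum of the positive coroots of $H_y$. Both this cocharacter and $\tilde\tau$ are defined in $G_{\rm sc}$.

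### 4.2. Results of Ngô

Let $\tilde{\mathcal A}_\sigma\to\mathcal A_\sigma$ be the $W_y$-torsor of cameral points above $\infty$. Let $f_\sigma:\tilde M_\sigma\to\tilde{\mathcal A}_\sigma$ be the pulled-back fibration.

We use the following results of [N]. They are stated there in large characteristic, and we use their standard forms over $\mathbb C$. The complex support theorem, for rationally smooth spaces and Hodge modules, is treated in [dCRS, Appendix].

**(N1)** [§4, §6.1] The stack $\mathcal M_\sigma$ is smooth and Deligne–Mumford. It is proper and flat over $\mathcal A_\sigma$, of relative dimension
$$n=\dim\mathcal A_\sigma-r\deg D.$$
The Picard stack $\mathcal P$ of torsors under the regular centralizer makes it a weak abelian fibration. The abelian quotient of $\mathcal P_a^\circ$ has first homology canonically $\mathbb V_a$. Its affine part thus has dimension $\delta(a)=n-\gamma(a)$.

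**(N2)** [§6.3, applied to $\check G$] For fixed $y$, the $\tilde{\mathcal A}_{(y,\tau)}$ embed as disjoint closed subvarieties of $\tilde{\mathcal A}$. Their union is the locus where $W_{\tilde a}$ fixes $s_y$ and $R_{\tilde a}\subset W_y$.

**(N3)** [§5.5, §§6.2–6.5] Modification at $\infty$ gives a surjection $X\to\pi_0(\mathcal P)$ over $\tilde{\mathcal A}_\sigma$. A character $\kappa\in\check T$ factors through $\pi_0(\mathcal P_{\tilde a})$ exactly on the closed locus
$$\tilde{\mathcal A}_{\sigma,\kappa}=\{\tilde a\in\tilde{\mathcal A}_\sigma: W_{\tilde a}\text{ fixes }\kappa,\ R_{\tilde a}\subset W(s_y,\kappa)\}.$$
The ordinary and perverse direct images split into $\kappa$-parts. The Kostant section identifies $R^{2n}f_{\sigma*}\Lambda$ with $\Lambda[\pi_0(\mathcal P)]$. Its $\kappa$-part is the constant sheaf on $\tilde{\mathcal A}_{\sigma,\kappa}$. A generator is the $\kappa$-component $v_\kappa$ of the class $v$ of the Kostant component.

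**(N4)** [§7.2, §7.4] Assume $\delta$-regularity: every irreducible $B\subset\tilde{\mathcal A}_\sigma$ has codimension at least the generic value $\delta_B$ of $\delta$. If $B$ is a support of the $\kappa$-part, then $\operatorname{codim}B=\delta_B$. Moreover, near its generic point, $(R^{2n}f_{\sigma*}\Lambda)_\kappa$ has a nonzero direct summand supported on $B$. The generic stalk of the sum of the summands with support $B$ is a free module over $\bigwedge^\bullet\mathbb V_a$ under cap product.

The hypothesis of (N4) follows from a Severi-type inequality, which we prove directly.

**Lemma 7.** *If $S\subset\mathcal A^\circ$ is irreducible and $a\in S$ is general, then $\dim S\le\gamma(a)+r\deg D$.*

*Proof.* Shrink $S$ so that it is smooth, the $Y_a$ form a smooth family, and distinct branch points stay distinct. Near a ramification point, the cover has the form $z=z_0(a)+w^k$.

Differentiate $\lambda_a$ along a vector of $T_aS$, keeping the point of $C$ fixed. Since $\dot w=-\dot z_0/(kw^{k-1})$, the derivative has poles bounded by the ramification divisor. It therefore belongs to
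$$H^0\big(Y_a,\mathfrak t\otimes K_{Y_a}(\pi^*D)\big)^W .$$
It determines the tangent vector, because $a$ is the image of $\lambda_a$ under $\mathfrak t\to\mathfrak t/W$.

The displayed space is dual to $H^1(C,\mathcal F(-D))$, where $\mathcal F=(\pi_*\mathcal O_{Y_a}\otimes\mathfrak t^*)^W$ has rank $r$. Anisotropy gives $h^0(\mathcal F)=0$, and Hodge theory gives $h^1(\mathcal F)=\gamma(a)$. So the space has dimension $\gamma(a)+r\deg D$. ∎

The map $\tilde{\mathcal A}_\sigma\to\mathcal A^\circ$ is finite. Lemma 7 and (N1) therefore give $\operatorname{codim}B\ge n-\gamma_B=\delta_B$, as required.

### 4.3. Proof of Theorem 2

Fix $\sigma$ and $\kappa$. A direct summand of a constant sheaf of rank one is supported on an open and closed subset. By (N3) and (N4), every support of the $\kappa$-part is therefore an irreducible component $B$ of $\tilde{\mathcal A}_{\sigma,\kappa}$. Every component occurs, because $v_\kappa$ is nonzero there.

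Near a general point $\tilde a\in B$, the $\kappa$-part is a sum of shifted pure local systems on $B$. Thus $H^m(M_{\sigma,a})_\kappa$ is pure of weight $m$, and it vanishes for $m>2n$. Verdier duality exchanges $\kappa$ with $\kappa^{-1}$, which has the same locus. So the group also vanishes for
$$m<2\operatorname{codim}B=2n-2\gamma_B.$$

By purity, the toric part of $H_1(\mathcal P_a^\circ)$, which has weight $-2$, acts by zero. The cap product hence factors canonically through $\bigwedge^\bullet\mathbb V_a$. This algebra has top degree $2\gamma_B$. Freeness and the degree bounds now show that
$$\textstyle\bigwedge^j\mathbb V_a\longrightarrow H^{2n-j}(M_{\sigma,a})_\kappa,\qquad \beta\longmapsto\beta\cap v_\kappa$$
is an isomorphism. It is a morphism of variations of Hodge structure, up to Tate twist. Intermediate extension gives canonical isomorphisms
$${}^p\mathcal H^i(f_{\sigma*}IC_{\tilde M_\sigma})\cong\bigoplus_\kappa\ \bigoplus_{B\subset\tilde{\mathcal A}_{\sigma,\kappa}}IC_B\big(\textstyle\bigwedge^{\gamma_B-i}\mathbb V_B\big), \tag{6}$$
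where $B$ runs over irreducible components.

We check that (6) respects all the group actions.

The group $W_y$ fixes $v$ and the cap product, since both come from $\mathcal A_\sigma$. It acts on $X$ in the standard way, so it sends $v_\kappa$ to $v_{w\kappa}$.

By (a), an element $\omega\in\Omega$ similarly sends $v_\kappa$ in the sector $(y,\tau)$ to $v_{w_\omega\kappa}$ in the sector $(\omega y,\tau)$. It respects the identifications with $\mathbb V_a$. Indeed, at the generic point of $C$, the regular centralizer in each sector is the centralizer of $\phi$ in $G$.

Finally, normalize the modification by $\nu\in X$ to increase the degree by the class of $\nu$, and let $X$ act by pullback. Multiplication by $\zeta(\deg E)$ then takes the $\kappa$-part to the $\zeta\kappa$-part. By (b), it fixes $v$. Hence it sends $v_\kappa$ to $v_{\zeta\kappa}$.

Now push (6) forward to $\mathcal A^\circ$, take $W_y$-invariants, sum over $\sigma$, and take $\Omega_G$-invariants. By (5), the left side becomes ${}^p\mathcal H^i(\mathcal K_G^L)|_{\mathcal A^\circ}$.

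For the right side, (N2) and (N3) identify $\coprod_{\tau,\kappa}\tilde{\mathcal A}_{(y,\tau),\kappa}$ with the locus $\tilde{\mathcal B}_y\subset\tilde{\mathcal B}$ where $s=s_y$. The facts about alcoves give
$$\Big(\coprod_y\tilde{\mathcal B}_y/W_y\Big)\Big/\Omega_G=\mathcal B .$$
On this quotient, $\omega\in\Omega$ acts by
$$[\tilde a,s_y,\kappa]\longmapsto[w_\omega\tilde a,\ z_\omega w_\omega s_y,\ w_\omega\kappa]=[\tilde a,z_\omega s_y,\kappa].$$
Thus we obtain the formula of Theorem 2 on $\mathcal A^\circ$, equivariantly, in each perverse degree.

By Proposition 5, each ${}^p\mathcal H^i(\mathcal K^L_G)$ is the intermediate extension of its restriction to $\mathcal A^\circ$. By the decomposition theorem, each isotypic summand of $\mathcal K_G^L$ is the sum of its shifted perverse cohomology sheaves. This proves Theorem 2. ∎

## 5. Removing the poles

**Proposition 8.** *Let $L=K$ or $\deg L>2g-2$. There are a large line bundle $L'\supset L$ and a function $f$ on $\mathcal A^{L'}$, both the same for $G$ and $\check G$, such that*
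$$i_*\mathcal K_G^L\cong\varphi_f\mathcal K_G^{L'}$$
*equivariantly for $Z\times\check Z$. Here $i:\mathcal A^L\hookrightarrow\mathcal A^{L'}$ is the inclusion.*

We also write $f$ for its pullbacks. Vanishing cycles are exact for the perverse t-structure. They commute with proper direct images and with good moduli morphisms of stacks with affine diagonal [K2, Appendix]. By Proposition 5, $h$ is proper on the support of $\mathcal{BPS}^{L'}$. Hence
$$\varphi_f\mathcal K_G^{L'}\cong h_*\,{}^p\mathcal H^0\big(p_*\varphi_fIC_{\mathcal I^{L'}}\big). \tag{7}$$
It remains to compute $\varphi_fIC_{\mathcal I^{L'}}$.

### 5.1. The case $\deg L>2g-2$

Choose a nonempty reduced divisor $\Delta$ such that $L'=L(\Delta)$ is large. Trivialize $L'|_\Delta$ and put
$$f=\sum_{x\in\Delta}\langle\phi(x),\phi(x)\rangle .$$
By Lemma 3, $f$ is smooth-locally the pullback of a nondegenerate quadratic form. Its critical locus is $\mathcal I^L$, with orthogonal normal bundle $\bigoplus_{x\in\Delta}\mathfrak h_E|_x$. Therefore
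$$\varphi_fIC_{\mathcal I^{L'}}\cong IC_{\mathcal I^L}\otimes\mathrm{or}^{\otimes\deg\Delta}.$$
Since $\deg\Delta\equiv\deg L\pmod2$, formula (7) proves the proposition in this case.

### 5.2. A deformation lemma

The next lemma compares two critical charts directly, so no separate comparison of orientations is needed.

**Lemma 9.** *Let $t:\mathcal U\to\mathbb A^1$ be a smooth morphism of stacks, and let $F$ be a function on $\mathcal U$. Suppose that the absolute and relative critical loci of $F$ coincide as closed substacks and lie in $\{F=0\}$. Suppose also that they are identified over $\mathbb A^1$ with $\mathcal Z\times\mathbb A^1$. Then the sheaves $\varphi_{F_c}IC_{\mathcal U_c}$ on $\mathcal Z$, for $c\in\mathbb C$, are canonically isomorphic.*

*Proof.* Put $Q=\varphi_FIC_{\mathcal U}$. In a smooth chart with coordinates $(x_i,t)$, equality of the critical loci gives $\partial_tF=\sum b_i\partial_{x_i}F$. The flow of $\partial_t-\sum b_i\partial_{x_i}$ locally trivializes the family of functions. So the natural map
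$$Q|_{t=c}[-1]\longrightarrow\varphi_{F_c}IC_{\mathcal U_c}$$
is an isomorphism.

The stalkwise Euler characteristic of $Q$ is the Behrend function of the critical locus [B, §1.2]. This function is intrinsic and is compatible with smooth pullback up to sign. It is therefore constant along $\mathbb A^1$.

Pull back to $V\times\mathbb A^1$, for an affine smooth chart $V\to\mathcal Z$, and embed $V$ in an affine space. The characteristic cycle of $Q$ depends only on its stalkwise Euler characteristic. It is thus a product with the zero section of $T^*\mathbb A^1$.

For a perverse sheaf, the microsupport is the support of the characteristic cycle. By [KS, Proposition 5.4.5], $Q$ is constant along $\mathbb A^1$. Hence the counit $\mathrm{pr}^*\mathrm{pr}_*Q\to Q$ is an isomorphism, where $\mathrm{pr}$ is the projection to $\mathcal Z$. This can be checked on underlying sheaves, so it also holds for Hodge modules. Every $Q|_{t=c}$ is therefore identified with $\mathrm{pr}_*Q$. ∎

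### 5.3. The case $L=K$

Choose a reduced divisor $\Delta$ such that $L'=K(2\Delta)$ is large. Choose $\eta\in H^0(L')$ generating $L'$ along $\Delta$. Put
$$f=\tfrac12\operatorname{Res}_\Delta\frac{\langle\phi,\phi\rangle}{\eta},$$
where $\operatorname{Res}_\Delta$ is the sum of the residues at the points of $\Delta$.

The classical truncation $\mathcal Z$ of $\hat{\mathcal I}$ classifies tuples $(E,\phi_0,s,\psi)$ with
$$(E,\phi_0,s)\in\mathcal I^K,\qquad\psi\in H^0(\mathfrak h_E),\qquad[\phi_0,\psi]=0.$$

Consider the stack
$$\mathcal U=\{(E,\phi,s,\xi,t):(E,\phi,s)\in\mathcal I^{L'},\ \xi\in H^0(\mathfrak h_E|_\Delta),\ (\phi/\eta)|_\Delta=t\xi\}.$$
By Lemma 3, it is smooth over $\mathbb A^1_t$. It is the deformation of $\mathcal I^{L'}$ to the normal bundle of $\mathcal I^{K(\Delta)}$. Since $f$ vanishes on that substack, $F=f/t$ is regular on $\mathcal U$.

At $t=1$ we recover $(\mathcal I^{L'},f)$. At $t=0$ we get the total space of $H^0(\mathfrak h_E|_\Delta)$ over $\mathcal I^{K(\Delta)}$, with function
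$$F_0=\operatorname{Res}_\Delta\langle\xi,\phi\rangle.$$
The stack $\mathcal I^K$ is the derived zero locus of the residue on $\mathcal I^{K(\Delta)}$. So $(\mathcal U_0,F_0)$ is the standard critical chart for its $(-1)$-shifted cotangent stack, with the standard orientation [K1]. Thus
$$\varphi_{F_0}IC_{\mathcal U_0}=\varphi_{\hat{\mathcal I}}. \tag{8}$$

**Claim.** *Both the absolute and the relative critical locus of $F$ are identified with $\mathcal Z\times\mathbb A^1$ by*
$$\phi=\phi_0+t\eta\psi,\qquad \xi=\psi|_\Delta .$$
*The function $F$ vanishes on them.*

*Proof.* Fix the conjugacy class of $s$. Pass to the smooth cover $\mathcal N\to\mathcal I^{L'}$ on which the $H$-bundle is trivialized over $2\Delta$. Give $\mathfrak k=\operatorname{Lie}H\otimes\mathcal O_{2\Delta}$ the nondegenerate form
$$(u,u')=\operatorname{Res}_\Delta\,\eta\langle u,u'\rangle .$$
The elements vanishing on $\Delta$ form a maximal isotropic subspace $\mathfrak k_+$. Choose an isotropic complement $\mathfrak k_-$.

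Put $\mu=(\phi/\eta)|_{2\Delta}=\mu_-+\mu_+$. Then $f=(\mu_-,\mu_+)$. The cover of $\mathcal U$ is cut out transversally in $\mathcal N\times\mathfrak k_-\times\mathbb A^1$ by $\mu_-=t\xi$, and on it $F=(\xi,\mu_+)$.

The deformation complex of $\mathcal N$ is $[\mathfrak h_E(-2\Delta)\to\mathfrak h_E\otimes L']$. It is Serre self-dual, and by (2) only its $\mathbb H^1$ can be nonzero. The transpose of $d\mu$ is, up to sign, the connecting map of
$$0\to[\mathfrak h_E(-2\Delta)\to\mathfrak h_E\otimes L']\to[\mathfrak h_E\to\mathfrak h_E\otimes L']\to\mathfrak h_E|_{2\Delta}\to0 .$$
Consequently,
$$(u,d\mu)=0\iff u=\psi|_{2\Delta}\text{ for some }\psi\in H^0(\mathfrak h_E)\text{ with }[\phi,\psi]=0, \tag{9}$$
and $\psi$ is unique. This holds over any affine test scheme, reduced or not.

Apply Lagrange multipliers to $F+(u_+,\mu_--t\xi)$, with $u_+\in\mathfrak k_+$. Set $u=\xi+u_+$. The relative critical equations are
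$$(u,d\mu)=0,\qquad\mu=tu .$$
By (9), they say that $u$ extends to a section $\psi$ commuting with $\phi$, and that $\phi_0=\phi-t\eta\psi$ has no poles.

The remaining coefficient of $dt$ is
$$-(u_+,\xi)=-\tfrac12(u,u)=-\tfrac12\operatorname{Res}_\Delta\,\eta\langle\psi,\psi\rangle .$$
It vanishes by the residue theorem. So the two critical loci coincide, and $F=\frac t2(u,u)=0$ on them.

Finally, $(E,\phi)$ is semistable if and only if $(E,\phi_0)$ is. Indeed, $\operatorname{ad}\psi$ is an endomorphism of both adjoint Higgs bundles. It preserves the maximal destabilizing subbundle of either one, and that subbundle then destabilizes the other. ∎

Lemma 9 and (8) now give
$$\varphi_fIC_{\mathcal I^{L'}}\cong\iota_*\varphi_{\hat{\mathcal I}},$$
where $\iota$ is the closed embedding $(\phi_0,\psi)\mapsto\phi_0+\eta\psi$. It induces a closed embedding $\bar\iota$ of good moduli spaces. Formula (7) becomes
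$$\varphi_f\mathcal K_G^{L'}\cong h_*\bar\iota_*\mathcal{BPS}^K.$$
The sheaf $\mathcal{BPS}^K$ is supported on $\{\psi=0\}$, where $\bar\iota$ is the ordinary inclusion. The right side is therefore $i_*\mathcal K_G^K$.

All these constructions preserve $\deg E$ and commute with $s\mapsto zs$. This proves Proposition 8. ∎

**Proof of Theorem 1.** Theorem 2 gives both assertions for the large bundle $L'$. Apply $\varphi_f$ and Proposition 8, and restrict to $\mathcal A^L$. ∎
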